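\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbf F}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\Hodd}{\mathcal H^{\mathrm{odd}}(2g-2)}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hdim}{HDim}
\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\NUE}{NUE}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\sys}{sys}

\title[Dichotomy in odd minimal strata]{Dichotomy for the Hausdorff dimension of nonergodic directions in odd minimal strata}
\author{Claude}
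\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $g\ge3$ we prove that, outside a finite union of proper orbit closures in $\Hodd$, the nonergodic directions of every translation surface have Hausdorff dimension $0$ or $\frac12$. The value is decided by the P\'erez-Marco condition on the vector of cross products of periods. Dichotomies of this kind were known for special loci in genus two; ours holds on a Zariski open subset of a stratum component. We also show that the same condition is necessary for positive dimension on every translation surface, in every stratum.
\end{abstract}
\maketitle

\section{Introduction}

Let $X=(X,\omega)$ be a translation surface of genus $g\ge2$ and area one. We write $\NE(X)$ for the set of directions in which the straight-line flow is not ergodic for area, and $\NUE(X)\supset\NE(X)$ for the set in which it is not uniquely ergodic. These sets have measure zero by Kerckhoff, Masur and Smillie \cite{KMS}. Masur \cite{Ma} proved that
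\begin{equation}\label{eq:masur}
\Hdim\NUE(X)\le\tfrac12 .
\end{equation}

The dimension is now known for almost every surface. Masur and Smillie \cite{MS} showed that it is positive. The value $\frac12$ was obtained for $\NUE$ by Athreya and Chaika \cite{AC} in $\mathcal H(2)$ and by Chaika and Masur \cite{CM} in hyperelliptic components. For $\NE$ it was obtained by Wei \cite{Wei2} in a component of $\mathcal H(g-1,g-1)$, and by Gottlieb Fenves \cite{GF} in all components.

Much less is known about individual surfaces. On a lattice surface, $\NUE(X)$ is countable \cite{Ve}. For two square tori glued along a slit, Cheung and Boshernitzan \cite{Ch} found uncountable sets of dimension $\frac12$ and $0$, respectively. For horizontal slits, Cheung, Hubert and Masur \cite{CHM} proved that no other value occurs and that a series of P\'erez-Marco decides between the two. Huang \cite{Hu} and Wei \cite{Wei1} extended this to slanted slits. Wei and Yang \cite{WY} treated the nonarithmetic eigenform loci of $\mathcal H(1,1)$, and \cite[Appendix A]{GF} also considers non-generic surfaces. Chaika and Masur ask whether any translation surface has dimension other than $0$ and $\frac12$ \cite[Question 1.8]{CM}.

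We answer this question, with an explicit criterion, on a Zariski open subset of a stratum component in every genus $g\ge3$.

\subsection{Statement of main results}
Let $\Sigma$ be the set of zeros of $\omega$, and let $e_1,\dots,e_r$ be a basis of $H_1(X,\Sigma;\Z)$. Writing $\times$ for the determinant on $\R^2$, put
\[
\Omega(X)=\big(\omega(e_a)\times\omega(e_b)\big)_{a<b}\in\R^d,\qquad d=\tbinom r2 .
\]
This vector is constant along $\SL_2(\R)$-orbits. It is rational exactly when the periods lie in a lattice, and then we call $X$ \emph{square-tiled}. Otherwise let $q_1<q_2<\cdots$ be its best approximation denominators for any norm on $\R^d$. The \emph{P\'erez-Marco condition} is
\begin{equation}\label{eq:PM}
\sum_k\frac{\log\log q_{k+1}}{q_k}<\infty .
\end{equation}
For the slit tori of \cite{CHM,Wei1}, the only possibly irrational entries of $\Omega(X)$ are rational multiples of the two coordinates of the slit.

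\begin{theorem}\label{thm:main}
Let $g\ge3$. There is a finite union $\cE$ of proper $\SL_2(\R)$-orbit closures in $\Hodd$ such that every $X\in\Hodd\setminus\cE$ satisfies
\[
\Hdim\NE(X)=\Hdim\NUE(X)\in\{0,\tfrac12\}.
\]
The value is $\frac12$ if and only if $X$ is not square-tiled and \eqref{eq:PM} holds.
\end{theorem}

In particular the theorem applies to every surface with dense orbit. Up to scaling, $\cE$ is a proper algebraic subvariety \cite{Fi}. There is also a version whose hypothesis can be read off a polygon. Splittings are defined in \S\ref{ss:split}.

\begin{theorem}\label{thm:explicit}
Let $g\ge3$. Suppose that $X$ splits along a vector $v$ into a cylinder and $g-1$ slit tori of pairwise distinct areas, and that none of these tori has a closed geodesic parallel to $v$. Then $\NE(X)$ and $\NUE(X)$ have dimension $\frac12$ if \eqref{eq:PM} holds, and dimension $0$ otherwise.
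\end{theorem}

One half of the criterion needs no hypothesis on the stratum.

\begin{theorem}\label{thm:zero}
Let $X$ be any translation surface of genus at least two that is not square-tiled. If \eqref{eq:PM} fails, then $\Hdim\NUE(X)=0$.
\end{theorem}

\begin{corollary}
In $\Hodd\setminus\cE$, we have $\Hdim\NE(X)=\frac12$ whenever $\Omega(X)$ is algebraic and irrational. The surfaces there with $\Hdim\NE(X)=0$ form a residual set of Hausdorff dimension $3$, which is the dimension of one orbit.
\end{corollary}
\begin{proof}
If \eqref{eq:PM} fails, then $\log q_{k+1}/\log q_k$ is unbounded. By \eqref{eq:best} below, $\Omega(X)$ is then a Liouville vector. Such vectors are not algebraic and form a set of dimension zero. Since $\Omega$ determines the periods up to $\SL_2(\R)$, the dimension statement follows. Square-tiled surfaces are dense, so in each period chart it is a residual condition that $q\Omega$ lie within $\exp(-e^q)$ of $\Z^d$ for infinitely many $q$. For irrational $\Omega$ this makes the series diverge.
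\end{proof}

We do not settle the question of Chaika and Masur in the other components or inside $\cE$. The criterion itself requires some exceptional set. A nonarithmetic lattice surface has $\Omega(X)$ algebraic and irrational, but only countably many nonergodic directions.

\subsection{Sketch of main ideas}
As in \cite{MS,CHM,Wei1}, we build a tree of splittings along which the exchanges of area are summable, and we alternate between a Diophantine and a Liouville construction. We use the cyclic Dehn twists of Cheung and Masur \cite{ChM} and Wei \cite{Wei2}. As in \cite{GF}, the branching comes from long horocycle segments. The arguments of \cite{Wei2,GF} average over the surface. For a fixed surface we need two new ingredients.

First, a twist that exchanges little area requires nearly parallel vectors in all the tori at once. The tori may be arithmetically related, so we cannot expect them to equidistribute independently. Lemma~\ref{lem:cluster} produces such vectors whatever the relations are. It rests on the fact that three directions determine a projective map.

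Second, we identify the obstruction to making the exchange smaller. Suppose that it cannot be reduced below order $1/\rho$. Proposition~\ref{prop:dio} shows that the surface is then extremely close to a square-tiled surface with $O(\rho)$ squares. This linear bound is what makes the criterion sharp. To prove it, we show that the matrix of cross products is congruent to a multiple of the standard symplectic matrix, modulo a number of size $1/\rho$. That matrix has rank two, and for $g\ge3$ this forces it to be rational.

\subsection{Outline of proof}
\subsubsection{Dimension $0$ case}
Between times $\log q_k$ and $c\log q_{k+1}$, a Teichm\"uller geodesic from $X$ follows a surface with at most $q_k$ squares. Outside a set of directions of dimension zero, its systole returns to size $q_k^{-1/2}$ at least about $\log\log q_{k+1}$ times. In \S\ref{s:zero} we combine this with a criterion of Trevi\~no.

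\subsubsection{Dimension $1/2$ case}
Each splitting in the tree has a level $\rho$. The Diophantine construction (\S\ref{ss:dio}) doubles the level and exchanges area at most $\rho^{-c}$. When it is obstructed, the Liouville construction (\S\ref{ss:lio}) uses affine automorphisms of the nearby square-tiled surface, and exchanges area $O(1/\rho)$ per step. If the distance to that surface is $\eta$, the obstruction disappears after $O(\log\log(1/\eta))$ steps. In \S\ref{s:half} we assemble the tree and sum the exchanges.

\section{Preliminary}

We write $|U|$ for area or length, and $u_s(x,y)=(x-sy,y)$. The \emph{slope} of $(x,y)$ is $x/y$.

\subsection{Splittings and twists}\label{ss:split}
Put $n=g-1\ge2$. A \emph{splitting} $\sigma$ consists of a vector $v$ and lattices $L_0,\dots,L_n\subset\R^2$ whose covolumes $a_i$ have sum one. We require that $v$ be primitive in $L_0$, and that $[0,v]$ embed in $T_i=\R^2/L_i$ for $i\ge1$.

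Cut each $T_i$ along the image of $[0,v]$, so that $T_0$ becomes a cylinder. Then glue the left bank in each piece to the right bank in the next, cyclically. The resulting surface $X(\sigma)$ has one cone point, of angle $2\pi(2n+1)$, and $H_1(X(\sigma);\Z)=\bigoplus_iL_i$. This is one of the configurations of \cite{EMZ}.

A \emph{marking} is a positively oriented basis of each $L_i$, that of $L_0$ being of the form $(v,w_0)$. It determines a vector $\Omega(\sigma)$.

\begin{lemma}\label{lem:odd}
The surfaces $X(\sigma)$ form an open subset of $\Hodd$.
\end{lemma}
\begin{proof}
The marked bases are period coordinates, so the set is open. We may deform $\sigma$ until $v$ is short and the periods are generic. A hyperelliptic involution would then preserve each piece, since it acts by $-1$ on homology. It would also reverse their cyclic order, which is impossible with at least three pieces.

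The spin quadratic form \cite{KZ} equals $1$ on every simple closed curve of winding number zero. So each $L_i$ with $i\ge1$ has Arf invariant $1$. The form also equals $1$ on $v$ and on the core $w_0+\dots+w_n$ of the annulus in the next proof. Hence it equals $1+n$ on $w_0$, and the total parity is $n+(1+n)\equiv1$.
\end{proof}

Choose primitive $w_i\in L_i$ with $v\times w_0=a_0$ and $0<v\times w_i<a_i$ for $i\ge1$. Choose $b_i\in L_i$ with $b_i\times w_i=a_i$, taking $b_0=v$. For $k\in\Z$ put
\[
c_i=b_i-v,\qquad W=\sum_{i=0}^nw_i,\qquad v_k=v+kW,\qquad y_i(k)=v_k\times w_i .
\]
The following is a variant of the twists in \cite{ChM,Wei2}.

\begin{lemma}\label{lem:twist}
If all $y_i(k)$ are positive, then $X(\sigma)$ has a splitting along $v_k$ with lattices and areas
\[
L_i(k)=\Z w_i+\Z(c_i+v_k),\qquad a_i(k)=a_i-y_i(0)+y_i(k).
\]
Its pieces satisfy $|T_i\triangle T_i(k)|\le y_i(0)+y_i(k)$.
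\end{lemma}
\begin{proof}
The piece $T_i$ is the union of a parallelogram with sides $v,w_i$ and a cylinder with core $w_i$ and crossing vector $c_i$. This cylinder is degenerate for $i=0$. The parallelograms form an annulus. Its universal cover is the region between a $W$-periodic polygonal line $\mathcal P$, whose edges are the $w_i$, and the line $\mathcal P+v=\mathcal P+v_k$. By hypothesis the same region is tiled by parallelograms with sides $v_k,w_i$. Attaching these to the unchanged cylinders gives the new pieces.
\end{proof}

\begin{theorem}[Masur--Smillie \cite{MS}]\label{thm:MS}
Let $U_j\subset X$ be subsurfaces, each bounded by two saddle connections of holonomy $v_j$, with areas bounded away from $0$ and $1$. If $\sum_j|U_j\triangle U_{j+1}|<\infty$ and $v_j\times\theta\to0$, then $\theta\in\NE(X)$.
\end{theorem}
Indeed, the $U_j$ converge in measure, and the area leaving $U_j$ in time $t$ is at most $2t|v_j\times\theta|$. So the limit is invariant.

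\subsection{Balanced splittings}
Fix a small $\alpha>0$. We call $\sigma$ \emph{$\alpha$-separated} if $a_i\ge\alpha$ for all $i$ and $|a_i-a_j|\ge\alpha$ for $1\le i<j\le n$. Outside \S\ref{s:zero}, constants may depend on $g$ and $\alpha$, and the lattices $L,L',L_i$ have covolume in $[\alpha/2,1]$. A lattice is \emph{$\kappa$-thick} if its nonzero vectors have length at least $\kappa$. We use the standard nondivergence estimate.

\begin{lemma}\label{lem:thick}
Let $\kappa\le\alpha/4$, and let $I$ be an interval such that $\sup_{s\in I}|u_sw|\ge\kappa$ for all nonzero $w\in L$. Then $u_sL$ is $\eps\kappa$-thick outside a set of $s\in I$ of measure $O(\eps|I|)$.
\end{lemma}
\begin{proof}
The intervals $\{s\in I:|u_sw|<\kappa\}$ are disjoint as $\pm w$ ranges over the primitive vectors. Since $u_sw$ is affine in $s$, it is shorter than $\eps\kappa$ on a proportion $O(\eps)$ of its interval.
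\end{proof}

A marked splitting is \emph{$(\rho,B)$-balanced} if $v=(1/\rho,0)$, the basis vectors of $L_1,\dots,L_n$ have length at most $B$, and $|w_0|\le B\rho$. We call $\rho\ge2$ its \emph{level}.

\begin{lemma}\label{lem:balance}
There are constants $B_1\le B_2$ with the following properties.
\begin{itemize}
\item[(i)] Suppose each $L_i$, $i\ge1$, contains $z_i$ with $0<v\times z_i\le1/\rho$. Then $G\sigma$ has a $(\rho,B_1)$-balanced marking for some $G\in\SL_2(\R)$. The norms of $G$ and of the change of marking are polynomially bounded in $\rho$, $|z_i|$, $(v\times z_i)^{-1}$ and the lengths of the original basis vectors.
\item[(ii)] If $\sigma$ is $(\rho,B_1)$-balanced and $S\ge1$, then $u_s\sigma$ has a $(\rho,B_2)$-balanced marking for a set of $s\in[0,S]$ of measure at least $3S/4$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (ii) follows from Lemma~\ref{lem:thick} by taking reduced bases. For (i), normalize $v=(1/\rho,0)$ and take $z_i$ primitive. Its second coordinate lies in $(0,1]$. Suppose $w\in L_i$ satisfies $|u_sw|<\alpha/4$ on $[0,S]$. Then its second coordinate is $O(1/S)$, so $|w\times z_i|<\alpha/2$ once $S$ is polynomially large. Thus $w\in\Z z_i$, and the bound on the second coordinate forces $w=0$. Now apply Lemma~\ref{lem:thick}.
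\end{proof}

\subsection{Best approximation vectors}
Write $\langle z\rangle$ for the distance from $z\in\R^d$ to $\Z^d$. For irrational $\Omega$, set $q_1=1$ and let $q_{k+1}$ be the least $q$ with $\langle q\Omega\rangle<\langle q_k\Omega\rangle$. The $q_k$ grow at least exponentially \cite{La}. The separation of distinct rational points and Dirichlet's theorem give
\begin{equation}\label{eq:best}
c\,q_{k+1}^{-1}\le\langle q_k\Omega\rangle\le Cq_{k+1}^{-1/d}.
\end{equation}

\begin{lemma}\label{lem:model}
Let $\Omega$ be the vector of cross products of $z_1,\dots,z_r\in\R^2$. Assume $|z_a|\le B$ and $|z_1\times z_2|\ge1/B$, where $B\ge2$. There is $C=C(r)$ such that, if $\eta=\|\Omega-p/N\|\le B^{-C}N^{-2}$ with $p\in\Z^d$, then there are $z_a^*$ within $B^C\eta$ of $z_a$ whose cross products are $p/N$. They generate a lattice of covolume at least $1/N$.
\end{lemma}
\begin{proof}
The Pl\"ucker quadrics vanish at $\Omega$. Their values at $p/N$ lie in $N^{-2}\Z$ and are $O(B^2\eta)$, so these vanish too. Keep $z_1$, rescale $z_2$, and define the other $z_a^*$ by their prescribed cross products with these two. The Pl\"ucker relations give the remaining cross products. All of them lie in $N^{-1}\Z$, which proves the last claim.
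\end{proof}

Area is an integral linear form in the cross products. So the perturbed surfaces obtained from this lemma below still have area one, and they have at most $N$ squares.

\section{Hausdorff dimension 0}\label{s:zero}

For a unit vector $\theta$, let $g_t$ contract $\theta$ by $e^{-t}$ and expand its orthogonal by $e^t$. Let $\sys$ denote the length of a shortest essential closed curve.

\begin{theorem}[Trevi\~no {\cite[Theorem 3]{Tr}}]\label{thm:trevino}
If $\int_0^\infty\sys(g_tX)^2\,dt=\infty$, then the direction $\theta$ is uniquely ergodic.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Let $2\ell$ be the length of a shortest saddle connection of $X$. Call $\theta$ \emph{Diophantine} if, for some $N$,
\begin{equation}\label{eq:diodir}
|\omega(\xi)\times\theta|\ge(2+\|\xi\|)^{-N}
\quad\text{for all }\xi\in H_1(X,\Sigma;\Z)\text{ with }|\omega(\xi)|\ge\ell .
\end{equation}
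For every $N$, the other directions are covered by arcs of length $O((2+\|\xi\|)^{-N})$ indexed by $\xi$. So they have dimension zero. We show that every Diophantine $\theta$ is uniquely ergodic.

Put $R=2N+3$. Let $k$ be large, and suppose that
\begin{equation}\label{eq:window}
\log q_k\le t,\qquad Rt+1\le\frac{\log q_{k+1}}{3d}.
\end{equation}
By \eqref{eq:best} and Lemma~\ref{lem:model}, there is a square-tiled surface $X_k$ within $O(e^{-3Rt})$ of $X$ in period coordinates. It covers $\R^2/\Lambda$ with degree at most $q_k$, where $\Lambda$ is its period lattice.

We claim that $g_s\Lambda$ is $\frac12q_k^{-1/2}$-thick for some $s\in[t,Rt]$. Two independent vectors cannot both be shorter than $q_k^{-1/2}$. So if the claim fails, a single primitive $z\in\Lambda$ is short throughout $[t,Rt]$. Then $|z|\le e^t$ and $|z\times\theta|\le e^{-Rt}$. The surface $X_k$ has a saddle connection of holonomy $mz$ with $1\le m\le q_k\le e^t$. Its class $\xi$ satisfies
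\[
\|\xi\|=O(e^{2t}),\qquad|\omega(\xi)|\ge\ell,\qquad|\omega(\xi)\times\theta|=O(e^{-(R-1)t}).
\]
This contradicts \eqref{eq:diodir} and proves the claim.

Hence $\sys(g_{s'}X_k)\ge cq_k^{-1/2}$ for $s'\in[s,s+1]$. There is a piecewise affine homeomorphism $X_k\to X$ with derivative $I+O(e^{-3Rt})$. Its conjugate by $g_{s'}$ is $2$-bi-Lipschitz, so the same bound holds for $X$ with a smaller $c$.

Apply this to all $t=(2R)^j\log q_k$, $j\ge0$, that satisfy \eqref{eq:window}. We obtain
\[
\int_{\log q_k}^{\log q_{k+1}}\sys(g_sX)^2\,ds\ge\frac{c(\log\log q_{k+1}-\log\log q_k)-C}{q_k}.
\]
Since $\sum_k(1+\log\log q_k)/q_k$ converges, Theorem~\ref{thm:trevino} applies.
\end{proof}

\section{The two constructions}

\subsection{Diophantine construction}\label{ss:dio}
This subsection proves the main step.

\begin{proposition}\label{prop:dio}
There is $c>0$ such that for every $P\ge1$ there is $C$ with the following property. Let $\rho\ge C$, and let $\sigma$ be $\alpha$-separated and $(\rho,2B_2)$-balanced. Then one of the following holds.
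\begin{itemize}
\item[(a)] $X(\sigma)$ has a marked splitting $\sigma'$ whose slit has slope in $[\rho^P,\rho^C]$, such that $\sum_{i\ge1}|T_i\triangle T_i'|\le\rho^{-c}$ and $G\sigma'$ is $(2\rho,B_1)$-balanced for some $G\in\SL_2(\R)$. Both $G$ and the change of marking have norm at most $\rho^C$.
\item[(b)] $\|\Omega(\sigma)-p/N\|\le\rho^{-P}$ for some $p\in\Z^d$ and some positive integer $N\le C\rho$.
\end{itemize}
\end{proposition}

\subsubsection{Clusters}
Use coordinates in which $v=(1,0)$. A vector $w$ then has first coordinate $x(w)$, \emph{height} $y(w)=v\times w$, and slope $s(w)$.

An interval $I$ is \emph{$Q$-free} for $L$ if no nonzero $w\in L$ satisfies $|x(w)-sy(w)|<Q$ throughout $I$. By Minkowski's theorem this forces $|I|\ge Q^2/2$.

A \emph{$K$-cluster} for $L_1,\dots,L_m$ consists of primitive vectors $w_i\in L_i$, with heights $y_i$ and slopes $s_i$, and a number $t$, such that
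\[
0<y_i\le1/K,\qquad0\le y_i(t-s_i)\le1/K .
\]

Let $\Lambda\le H$ be large, and let $\delta^{-1}$ be a sufficiently large fixed power of $H$. Put $G_s(x,y)=(\delta(x-sy),\,y/\delta)$. Suppose that $G_{s_*}L$ and $G_{s_*}L'$ are $\kappa$-thick for a fixed $\kappa$. A \emph{test vector} is a primitive $u\in L$ with $0<y(u)\le\delta H$ and $s(u)\in[s_*,s_*+\delta^{-2}]$. A primitive $z\in L'$ is a \emph{partner} of $u$ if
\[
0\le y(z)\le\Lambda y(u),\qquad|x(z)-s(u)y(z)|\le\Lambda .
\]

Thickness gives $y(z)\ge c\delta$. So $G_{s_*}u$ and $G_{s_*}z$ have length $O(H^2)$ and make an angle $O(\delta H)$. The images of distinct test vectors make an angle at least $cH^{-2}$. Hence $z$ is a partner of at most one test vector. Also, $u$ has at most one partner in $L'$, because two partners have cross product at most $2\Lambda^2y(u)<\alpha/2$.

\begin{lemma}\label{lem:three}
Suppose three test vectors have partners in $L'$. Then there is a linear map $A$, with $\det A>0$ and with $AL\subset L'$ of index $H^{O(1)}$, such that $\hat A=A/\sqrt{\det A}$ satisfies
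\[
\|G_{s_*}\hat AG_{s_*}^{-1}-I\|\le\delta H^{O(1)} .
\]
Every test vector $u$ with a partner $z$ has $Au$ parallel to $z$. The exponents $O(1)$ are absolute.
\end{lemma}
\begin{proof}
Work after applying $G_{s_*}$. Consider the projective map taking the three directions to those of their partners. In reduced bases it is given by an integer matrix $A$ of size $H^{O(1)}$. It moves three $cH^{-2}$-separated directions by $O(\delta H)$, so it is within $\delta H^{O(1)}$ of the identity. For any further pair $u,z$, the number $Au\times z$ is a multiple of the covolume of $L'$ and has size at most $\delta H^{O(1)}$. So it is zero.
\end{proof}

\begin{lemma}\label{lem:cluster}
There is $e=e(n)$ such that the following holds for $m\le n$ and large $K$. Suppose $I$ is $K^e$-free for $L_1,\dots,L_m$. Then $L_1$ has a basis $u,u'$ such that each of $u,u',u+u'$ is the vector $w_1$ of a $K$-cluster with $t,s_i\in I$ and $y_i\ge K^{-e}$.
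\end{lemma}
\begin{proof}
We use induction on $m$. Let $Q$ be a power of $K$ that suffices for fewer lattices, with $Q=1$ if $m=1$. Put
\[
R=6KQ,\qquad\Lambda=R^m,\qquad M_l=\Lambda^{5l}\ \ (1\le l\le m),\qquad H=6M_m .
\]
Take $\delta$ as above, and $e$ with $K^e\ge\delta^{-2}$. By Lemma~\ref{lem:thick}, there is $s_*$ in the middle third of $I$ at which all $G_{s_*}L_j$ are uniformly thick. Fix $2m-1$ subintervals of $[s_*,s_*+\delta^{-2}]$ whose lengths and mutual distances are comparable to $\delta^{-2}$. We call them arcs.

\emph{Step 1: excluding low partners.} Fix an arc and a scale $l$. There are at least $cM_l^2$ triples $u,u',u+u'$, with $u,u'$ a basis of $L_1$, whose slopes lie in the arc and whose heights lie in $[\delta M_l,6\delta M_l]$. Indeed, take any primitive $u$ with slope in the middle half of the arc and height in $[\delta M_l,2\delta M_l]$, and complete it by $u'$ of height in $[2\delta M_l,4\delta M_l]$. Each vector lies in $O(1)$ of these triples.

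A partner $z$ with $y(z)<y(u)/\Lambda$ satisfies $|G_{s_*}z|=O(M_l/\Lambda)$. So there are only $O(M_l^2/\Lambda^2)$ such partners. For each arc and scale, select a triple whose members have no such partner in any $L_j$, $j\ge2$. Every partner $z$ of a selected vector $u$ then satisfies
\[
|s(z)-s(u)|\le\Lambda^2/y(u).
\]
Call it \emph{tight} if $|s(z)-s(u)|\le\Lambda^{-2}/y(u)$.

\emph{Step 2: making all partners tight.} Fix $j\ge2$. Let $l_j$ be the largest scale, if there is one, at which selected vectors in three different arcs have partners in $L_j$. The map of Lemma~\ref{lem:three} moves these three well-separated slopes by $O(\Lambda^2/\delta M_{l_j})$. It therefore moves every slope in $[s_*,s_*+\delta^{-2}]$ by the same order. So at scales below $l_j$, all partners in $L_j$ are tight.

Thus at any scale other than $l_j$, at most two arcs have a non-tight partner in $L_j$. There are $m$ scales and $2m-1$ arcs. Hence some selected triple has only tight partners.

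\emph{Step 3: passing to a smaller interval.} Let $u$ be any member of this triple. It has at most $m-1$ partners. Choose $0\le r<m$ such that none of them has $y(z)/y(u)\in(R^r,R^{r+1}]$. Put
\[
\ell=\frac1{3KR^ry(u)},\qquad I'=[s(u)+\ell,\,s(u)+2\ell]\subset I .
\]
Set $w_1=u$, and set $w_j=z$ whenever $L_j$ contains a partner with $y(z)\le R^ry(u)$. By tightness their slopes are within $\ell$ of $s(u)$. Their heights lie in $[\delta,\delta H^2]$. So they satisfy the cluster inequalities for every $t\in I'$.

The interval $I'$ is $Q$-free for each remaining lattice. Otherwise that lattice contains a primitive $z$ with
\[
0\le y(z)<2Q/\ell=R^{r+1}y(u),\qquad|x(z)-s(u)y(z)|<3Q .
\]
This is a partner, and by the choice of $r$ it has already been used. The inductive hypothesis on $I'$ completes the cluster. If no lattice remains, take any $t\in I'$.
\end{proof}

We \emph{complete} a $K$-cluster for $L_1,\dots,L_n$ by a vector $w_0\in L_0$ of height $a_0$ and slope $s_0\in[t+1,t+1+1/a_0]$. For $i\ge1$ put $x_i=y_i(s_0-s_i)$, so that $y_i\le x_i=O(1/K)$. From $w_j\times w_i=y_iy_j(s_j-s_i)$ we get
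\begin{equation}\label{eq:W}
W\times w_i=(v\times W)x_i-y_i\sum_{j\ge1}x_j\asymp x_i,\qquad
W\times w_0=-a_0\sum_{j\ge1}x_j .
\end{equation}
So Lemma~\ref{lem:twist} applies for $1\le k\le\sqrt K$. For $i,j\ge1$ we have
\begin{equation}\label{eq:heights}
y_i(k)\asymp kx_i=O(K^{-1/2}),\qquad w_i\times w_j=O(K^{-2}).
\end{equation}

\subsubsection{Good twists}
We prove Proposition~\ref{prop:dio} by contradiction. First fix the parameters
\[
K_0=\rho^{3c},\qquad K_1=K_0^{3e},\qquad Q=K_1^{5e},\qquad\Lambda=H=6K_1Q .
\]
Let $\delta^{-1}$ be a large fixed power of $H$, and put $D=\delta^{-2}$. Choose $c$ so small that $D^{7e}\le\rho^{1/2}$.

Suppose the proposition fails for some $P$. Then for each $\nu\in\mathbb N$ there are $\rho_\nu\ge\nu$ and $\sigma_\nu$ for which (a) and (b) both fail with $C=\nu$. Fix a nonprincipal ultrafilter on $\mathbb N$. For the rest of \S\ref{ss:dio}, all objects are sequences indexed by $\nu$, and assertions hold for almost all $\nu$. Implied constants are independent of $\nu$, and integers are counted for each $\nu$ separately.

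A sequence is \emph{moderate} if it is bounded by a fixed power of $\rho$. It is \emph{negligible} if it is bounded by every fixed negative power of $\rho$. Moderate sequences modulo negligible ones form an ordered field $\F$, Robinson's asymptotic field \cite{LR}. The moderate integer sequences form a subring $\bZ$. Greatest common divisors can be taken term by term. So finitely generated ideals of $\bZ$ are principal, and $\bZ$ is integrally closed in its fraction field $\bQ$. We view lattices as $\bZ$-modules, and read algebraic identities in $\F$.

Let $\cC=\{0<y<\rho^{-P}x\}\subset\F^2$, in the coordinates of $\sigma$. Put
\[
\Gamma_i=v\times L_i\subset\F\qquad(i\ge1).
\]
We shall consider splittings with moderate data which have the following three properties, as $\sigma$ does:
\begin{itemize}
\item the areas are within $o(1)$ of those of $\sigma$;
\item $v$ is the original slit or lies in $\cC$;
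\item each $\Gamma_i$ contains a positive element that is $O(1/\rho)$.
\end{itemize}

The argument of Lemma~\ref{lem:balance}(i) shows that such a splitting has moderate intervals, arbitrarily far to the right, that are $\rho^{1/2}$-free for $L_1,\dots,L_n$. Vectors with positive height and large enough slope lie in $\cC$. From now on a \emph{cluster} is a completed $K$-cluster with $K\ge K_0$, moderate data, non-negligible heights, and vectors in $\cC$. Lemma~\ref{lem:cluster} supplies clusters for all $K_0\le K\le D^7$.

Given a cluster, put
\[
\hat\Gamma_i=\Gamma_i+\bZ(W\times w_i)+\bZ(W\times c_i).
\]
After the twist, $\Gamma_i(k)$ is generated by $v_k\times w_i$ and $v_k\times c_i$, so it lies in $\hat\Gamma_i$. We call $k\in[1,\sqrt K]$ \emph{good} if, for each $i\ge1$, either $\Gamma_i(k)$ is not cyclic, or $\hat\Gamma_i$ is cyclic and contains $\Gamma_i(k)$ with index $O(1)$.

\begin{lemma}\label{lem:good}
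Every cluster has at least $K^{1/3}$ good values of $k$.
\end{lemma}
\begin{proof}
The generators of $\Gamma_i(k)$ have the form $f_0+kf_1$ and $h_0+kh_1$, where
\[
f_0h_1-f_1h_0=(v\times W)(w_i\times c_i)\ne0 .
\]
If $\Gamma_i(k)$ is cyclic, the ratio of its generators lies in $\bQ\cup\{\infty\}$. If this happens for three values of $k$, then this M\"obius function of $k$ is defined over $\bQ$, so $\hat\Gamma_i$ is cyclic. Thus a noncyclic $\hat\Gamma_i$ excludes at most two values.

If $\hat\Gamma_i$ is cyclic, divide by a generator. Then $f_0,f_1,h_0,h_1$ are coprime integers with moderate determinant $\Delta_i\ne0$. A prime power divides both generators only if it divides $\Delta_i$, and then for at most one residue class of $k$.

For each prime dividing $\prod_i\Delta_i$, take its least power exceeding $n$, and exclude these at most $n$ classes. The number of such primes is $J=O(\log\rho/\log\log\rho)$. By inclusion and exclusion, at least
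\[
\sqrt K\,(n+1)^{-J}-(n+1)^J=K^{1/2-o(1)}
\]
values survive. For these, each greatest common divisor is bounded in terms of $n$.
\end{proof}

A \emph{state} is a splitting reached from $\sigma$ by a finite number of good twists, that number being independent of $\nu$. By Dirichlet's theorem, a noncyclic $\Gamma_i$ contains positive elements below any fixed negative power of $\rho$. So all states have the three properties listed above. By \eqref{eq:heights}, reaching a state changes $T_1,\dots,T_n$ by total area $O(K_0^{-1/2})\le\rho^{-c}$.

Call $T_i$ \emph{coarse} if $\Gamma_i=\gamma_i\bZ$ with $\gamma_i\asymp1/\rho$. In that case put
\[
\cG_i=\bigcup_m(\gamma_i/m)\bZ,
\]
where $m$ ranges over the ordinary positive integers. Suppose $T_i(k)$ is coarse after a good twist. Then $\Gamma_i$, $\hat\Gamma_i$ and $\Gamma_i(k)$ are all cyclic, with generators comparable to $1/\rho$. So $T_i$ was already coarse, $\cG_i$ is unchanged, and $\hat\Gamma_i\subset\cG_i$.

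Choose a state with the fewest coarse tori. If it has none, make one more good twist, so that the slit lies in $\cC$. Each $\Gamma_i$ now has a positive element smaller than $1/(2\rho)$. Lemma~\ref{lem:balance}(i) gives (a) with a fixed $C$, which is a contradiction.

We may therefore assume that some torus is coarse, and we consider only descendants of the chosen state. They all have the same coarse indices and the same groups $\cG_i$. By Lemma~\ref{lem:good}, \emph{every cluster at every such state satisfies}
\begin{equation}\label{eq:constraint}
W\times w_i\in\cG_i,\qquad W\times c_i\in\cG_i\qquad\text{for each coarse }T_i .
\end{equation}

\subsubsection{Separating the tori}
To use \eqref{eq:constraint}, we want to vary one $w_j$ while keeping the vectors in the other tori fixed. This requires that the lattices be unrelated.

For distinct $i,j\ge1$, call $(i,j)$ \emph{related} if some map
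\[
Az=\lambda\big(z+\tau(v\times z)v\big),\qquad\lambda>0,\quad|\tau|\le D,
\]
defined over $\F$, carries $L_i$ onto a sublattice of $L_j$ of index at most $D$.

\begin{lemma}\label{lem:unrelated}
Some state has no related pair.
\end{lemma}
\begin{proof}
Take a cluster with $K=D^7$. For distinct $i,j\ge1$ and integers $1\le p,q\le D$, consider the cubic
\[
f(k)=p^2y_j(k)^2a_i(k)-q\,y_i(k)^2a_j(k).
\]
By Lemma~\ref{lem:good}, there is a good $k$ at distance at least $\frac12$ from the roots of all those cubics that are nonzero. For this $k$, the value $f(k)$ is negligible only if $f$ is the zero polynomial over $\F$.

Suppose $(i,j)$ is related after the twist, by a map $A$ of index $q$. Then $\lambda^2a_i(k)=q\,a_j(k)$. By \eqref{eq:heights},
\[
Aw_i\times w_j=\lambda\big(w_i\times w_j+\tau y_i(k)y_j(k)\big)=O(D^{3/2}/K).
\]
This number is a multiple of $a_j(k)$, so it vanishes. Hence $Aw_i=pw_j$, where $p$ is a positive divisor of $q$. Taking heights gives $\lambda y_i(k)=p\,y_j(k)$. So $f(k)=0$, and $f$ vanishes identically.

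By \eqref{eq:W}, the linear functions $y_i(\cdot)$ and $y_j(\cdot)$ are nonconstant. A cubic has at most one multiple root, so $y_j(\cdot)=\mu y_i(\cdot)$ for some $\mu$. This means that $w_j=\mu w_i$. It follows that $a_j(\cdot)$ is proportional to $a_i(\cdot)$, and the leading coefficients show that the ratio is again $\mu$. Thus
\begin{equation}\label{eq:tied}
w_i/a_i=w_j/a_j .
\end{equation}
Since $Aw_i$ is parallel to $w_i$, we also have $\tau=0$. By \eqref{eq:tied}, the single linear map $z\mapsto z+k(z\times w_i)W/a_i$ takes $L_i$ to $L_i(k)$ and $L_j$ to $L_j(k)$. It commutes with the scalar $A$. So $(i,j)$ was related before the twist.

Thus the twist creates no related pair, and it destroys each one for which \eqref{eq:tied} fails. Given two tori, label them so that $\mu=a_j/a_i<1$. This is where distinct areas are used. Apply Lemma~\ref{lem:cluster} with $L_i$ first. If \eqref{eq:tied} held for both $w_i=u$ and $w_i=u'$, then $\mu L_i\subset L_j$. This would give $\mu^2a_i\ge a_j$, which is false. So we can destroy the related pairs one at a time.
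\end{proof}

The next proof is an instance of the linearization method of Dani and Margulis \cite{DM}.

\begin{lemma}\label{lem:isolate}
Take a state with no related pair, and let $j\ge1$. There are a primitive $w_j\in L_j$ of height $y_j\asymp\delta$ and an interval $I'$ that is $Q$-free for all $L_i$ with $i\ne0,j$, such that
\[
\frac1{3K_1}\le y_j(t-s_j)\le\frac2{3K_1}\qquad(t\in I').
\]
The slope $s_j$ is moderate, and it can be made to exceed any given moderate number.
\end{lemma}
\begin{proof}
Call $s$ \emph{$\kappa$-thick} if all $G_sL_i$ with $i\ge1$ are. By Lemma~\ref{lem:thick}, we can choose constants $\kappa_0>\kappa_1>\kappa_2$ with two properties. There are arbitrarily large moderate $\kappa_0$-thick numbers $\bar s$. For $l=0,1$, at least half of any interval containing a $\kappa_l$-thick point is $\kappa_{l+1}$-thick.

Consider the maps $A$ with $\det A>0$ and $AL_j\subset L_i$ for some $i\ne0,j$, whose index obeys the bound in Lemma~\ref{lem:three}. For each $i$ we identify maps that differ by a positive scalar. Put
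\[
F_A(s)=\|G_s\hat AG_s^{-1}-I\| .
\]
The entries of this matrix are polynomials in $s$ of degree at most two.

At a $\kappa_2$-thick point, at most one $A$ for each $i$ has $F_A<\delta^{1/4}$. Indeed, let $A,A'$ be two such maps, and let $z\in L_j$ have $G_sz$ bounded. Then $Az\times A'z$ is a multiple of $a_i$ of size at most $\delta^{1/4}H^{O(1)}$, so it is zero. Three such directions $z$ show that $A$ and $A'$ are proportional.

In particular, fewer than $n$ maps have $F_A(\bar s)<\delta^{1/4}$. None of them commutes over $\F$ with the shears $u_s$. Otherwise $\hat A$ would be a shear with parameter at most $\delta^{-2}=D$, and $(j,i)$ would be related. So there is a moderate $S$ such that no $F_A$ stays below $\delta^{1/4}$ on all of $I=[\bar s,\bar s+S]$.

Consider all components $J$ of the sets $\{s\in I:F_A(s)<\delta^{1/4}\}$ that contain a $\kappa_1$-thick point. Half of each $J$ is $\kappa_2$-thick, so $\sum|J|\le2nS$. At an endpoint of $J$ we have $F_A=\delta^{1/4}$. By the Remez inequality, $F_A\le\delta^{1/2}$ on at most a proportion $O(\delta^{1/8})$ of $J$. Hence there is a $\kappa_1$-thick $s_*\in I$ with $F_A(s_*)>\delta^{1/2}$ for all $A$.

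By Lemma~\ref{lem:three}, at most two test vectors of $L_j$ at $s_*$ have partners in any given $L_i$. So some test vector $w_j$ of height comparable to $\delta$ has no partner at all. Put $\ell=1/(3K_1y_j)$ and $I'=[s_j+\ell,s_j+2\ell]$. As in Step 3 of Lemma~\ref{lem:cluster}, a vector violating $Q$-freeness on $I'$ would give a partner.
\end{proof}

\subsubsection{Recovering the periods}
Fix a state with no related pair.

\begin{lemma}\label{lem:sense}
Let $T_i$ be coarse, and let $j\ne0,i$. Then $L_j\times L_i\subset\cG_i$ and $L_j\times v\subset\cG_i$.
\end{lemma}
\begin{proof}
Write $K=K_1$, and take $w_j$ and $I'$ from Lemma~\ref{lem:isolate}. Apply Lemma~\ref{lem:cluster} on $I'$ to the other tori, with $L_i$ first, to obtain a $K^5$-cluster. Together with $w_j$ it forms a $K$-cluster, which we complete. Then $x_j\asymp1/K$, while $x_l=O(K^{-5})$ for $l\ne0,j$. Make a good twist. By \eqref{eq:heights},
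\[
c/K\le y_j(k)=O(K^{-1/2}),\qquad y_l(k)=O(K^{-9/2})\quad(l\ne0,j).
\]

Use coordinates in which $v_k=(1,0)$ and $w_0$ is vertical. For $l\ge1$, the first coordinate of $w_l$ is negative and comparable to $x_l$. So the $w_l$ with $l\ne0,j$ satisfy the $K$-cluster inequalities for every $t\in[0,K^3]$.

The interval $[0,K^3]$ is $K^{1/3}$-free for $L_j(k)$. Indeed, a violating vector has first coordinate at most $K^{1/3}$ and height $O(K^{-8/3})$. Its cross product with $w_j$ is $O(K^{-1/6})$, so it is a multiple of $w_j$. But its height is too small for that.

Apply Lemma~\ref{lem:cluster} to $L_j(k)$ alone. It gives a basis $z,z'$ such that $w_j$ can be replaced by any of $z,z',z+z'$ to form a $K_0$-cluster at the new state. These vectors lie between $v_k$ and $w_0$, hence in $\cC$. Completing the new clusters changes $w_0$ only by multiples of $v_k$.

The vectors $w_i$ and $c_i$ are the same in all three clusters, and $v_k\times w_i$ and $v_k\times c_i$ lie in $\cG_i$. Subtracting the three instances of \eqref{eq:constraint} shows that $L_j(k)\times w_i$ and $L_j(k)\times c_i$ lie in $\cG_i$. Now $L_j\subset L_j(k)+\bZ W$, and \eqref{eq:constraint} also holds for the first cluster. Hence
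\[
L_j\times w_i\subset\cG_i,\qquad L_j\times c_i\subset\cG_i .
\]
The first application of Lemma~\ref{lem:cluster} lets $w_i$ be either member of a basis of $L_i$. So $L_j\times L_i\subset\cG_i$. The last claim follows from $v=b_i-c_i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dio}]
Let $T_i$ be coarse, and put $\cG=\cG_i$. By Lemma~\ref{lem:sense}, every $\Gamma_j$ lies in $\cG$. So every torus is coarse, with the same group $\cG$. The lemma then gives $L_i\times L_j\subset\cG$ for all distinct $i,j\ge1$.

For any $i\ge1$, the first relation in \eqref{eq:constraint} now reads $w_0\times w_i\in\cG$. Letting $w_i$ run over a basis, we get $L_0\times L_i\subset\cG$. The second relation becomes
\[
0\equiv(w_0+w_i)\times(b_i-v)\equiv a_0-a_i\pmod{\cG}.
\]

So the $2g\times2g$ matrix of cross products of a marking has the form
\[
a_0J+\gamma M .
\]
Here $J$ is the standard symplectic matrix, $M$ has entries in $\bZ$, and $\gamma\asymp1/\rho$. This matrix has rank two. Hence $-a_0/\gamma$ is an eigenvalue of $J^{-1}M$ with multiplicity at least $2g-2$. For $g\ge3$ this is more than half of $2g$. So its minimal polynomial over $\bQ$ is linear. Being integral over $\bZ$, it lies in $\bZ$.

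All cross products therefore lie in $\gamma\bZ$. So does $1=\sum a_i$, which means that $N=1/\gamma$ belongs to $\bZ$. Moreover $N=O(\rho)$. The marking of our state differs from that of $\sigma$ by a moderate integer matrix. Hence $\Omega(\sigma)$ is at negligible distance from $N^{-1}\Z^d$. This is (b) with a fixed $C$, which is the final contradiction.
\end{proof}

\subsection{Liouville construction}\label{ss:lio}
Suppose that $\sigma'$ is a splitting of $X(\sigma)$ and that we replace it by $G\sigma'$. We call $G^{-1}$ the \emph{transition matrix}. It is \emph{$b$-transverse} if its norm is at most $\rho^b$ and its lower left entry has absolute value at least $\rho^{-b}$. The transition matrix in Proposition~\ref{prop:dio}(a) is $3C$-transverse.

In this subsection $P$ and $\rho$ are large, and exponents $O(1)$ do not depend on $P$. Suppose that a $(\rho,B_2)$-balanced splitting satisfies (b), with $\Omega_*=p/N$ and $N\le\rho^2$. Lemma~\ref{lem:model} gives a nearby splitting $\sigma_*$ with $\Omega(\sigma_*)=\Omega_*$ and slit $(1/\rho,0)$. The surface $X_*=X(\sigma_*)$ has at most $N$ squares. For a marked splitting $\sigma$ put
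\[
E(\sigma)=\Omega(\sigma)-\Omega_*\in\textstyle\bigwedge^2H^1(X_*;\R),\qquad\eta(\sigma)=\|E(\sigma)\| .
\]

We call $\sigma$ \emph{close} if $\eta(\sigma)\le\rho^{-P/3}$. We normalize a close splitting by $\SL_2(\R)$ so that it is $(\rho,2B_2)$-balanced and its periods are within $\rho^{O(1)}\eta(\sigma)$ of those of $\sigma_*$. Distinct rational points with denominator at most $\rho^2$ are $c\rho^{-4}$ apart. So a close splitting satisfies (b) only if $\eta(\sigma)\le\rho^{-P}$.

Let $w$ be a basis vector of $L_1$, up to sign, whose second coordinate is positive and comparable to $1$. On $X_*$, the directions $v$ and $w$ decompose into boundedly many cylinders, whose dimensions in lattice units are at most $N$. So $X_*$ has the following two affine automorphisms, which act on $\R^2$ and on homology with norm $\rho^{O(1)}$.
\begin{itemize}
\item A multitwist $\psi$ in the cylinders parallel to $w$, with derivative $z\mapsto z+\beta'(w\times z)w$ and $\beta'\ge1$. We fix $b_0=O(1)$ so that $D\psi$ and $D\psi^2$ are $(b_0-1)$-transverse.
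\item An automorphism $\varphi$ preserving each piece of $\sigma_*$, with derivative $u_{-\beta}$ and $\beta\ge\rho^{4b_0}$.
\end{itemize}
Both fix $\Omega_*$. We call a close $\sigma$ \emph{unstable} if $\|\varphi^*E(\sigma)-E(\sigma)\|\ge\rho^{-b_1}\eta(\sigma)$. The constant $b_1=O(1)$ comes from the next proof.

\begin{proposition}\label{prop:lio}
Let $\sigma$ be close, and put $\eta=\eta(\sigma)>0$.
\begin{itemize}
\item[(i)] If $\eta\le\rho^{-2P/5}$, then $X(\sigma)$ has an unstable close splitting $\sigma'$ with $|T_1\triangle T_1'|=O(1/\rho)$. The transition matrix is $b_0$-transverse, and $\eta(\sigma')$ is within a factor $\rho^{O(1)}$ of $\eta$.
\item[(ii)] Suppose that $\sigma$ is unstable, $\eta\le\rho^{-P}$, and $\rho^{P/4}\le S\le\eta^{-1/4}$. Then, for at least $S/2$ integers $k\in[S,2S]$, the surface $X(u_{k\beta}\sigma)$ has an unstable close splitting $\sigma'$ with $b_0$-transverse transition matrix, such that
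\[
|T_1\triangle T_1'|=O(1/\rho),\qquad S^{1/2}\eta\le\eta(\sigma')\le\eta^{1/3}.
\]
\end{itemize}
\end{proposition}
\begin{proof}
(i) Triangulate $X_*$ by saddle connections of length $O(\rho)$, including the slits. Apply $\psi^l$ with $l\in\{1,2\}$. The new triangles have sides $\rho^{O(1)}$ and area at least $1/(2N)$, so they persist on $X(\sigma)$. This gives a marked splitting $\sigma'$ with $E(\sigma')=(\psi^l)^*E(\sigma)$. Its transition matrix is within $\rho^{O(1)}\eta$ of $D\psi^l$.

The twist $\psi$ fixes the homotopy class of the cylinder with core $w$ in $T_1$. So this cylinder lies in both $T_1$ and $T_1'$. It fills each of them up to area $O(1/\rho)$.

It remains to choose $l$. Let $V\subset H^1(X_*;\R)$ be spanned by the real and imaginary parts of the form. Let $V^\perp$ be its symplectic complement. The linear part of $E=E(\sigma)$ in the deformation of periods lies in $\bigwedge^2V\oplus(V\wedge V^\perp)$. Both surfaces have area one, so $E$ is within $\rho^{O(1)}\eta^2$ of $V\wedge V^\perp$.

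Put $\varphi_l=\psi^l\varphi\psi^{-l}$. The derivatives of $\varphi_1$ and $\varphi_2$ are parabolic with different fixed lines. So the group they generate acts irreducibly on $V$ and contains a pseudo-Anosov map. A nonzero vector of $V\wedge V^\perp$ fixed by this group would embed $V^*\cong V$ equivariantly in $V^\perp$. This is impossible, because the leading eigenvalue on $H^1$ of an affine pseudo-Anosov map is simple \cite[Theorem 5.3]{Mc}.

The subspace $V\wedge V^\perp$ and the maps $\varphi_l^*$ are rational, of height $\rho^{O(1)}$. Cramer's rule therefore gives $\|\varphi_l^*E-E\|\ge\rho^{-O(1)}\eta$ for some $l\in\{1,2\}$. Since
\[
(\varphi^*-1)(\psi^l)^*=(\psi^l)^*(\varphi_l^*-1),
\]
this $l$ makes $\sigma'$ unstable.

(ii) Mark $u_{k\beta}\sigma$ by the image of the old marking under $\varphi^k$. Its periods are then within $\rho^{O(1)}S^2\eta$ of those of $\sigma_*$. Its error is $(\varphi^k)^*E$, a polynomial in $k$ of degree at most two, whose norm is at most $\rho^{O(1)}S^2\eta\le\rho^{O(1)}\eta^{1/2}$.

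By instability, some nonconstant coefficient of this polynomial has norm at least $\frac12\rho^{-b_1}\eta$. So its norm is at least $cS\rho^{-b_1}\eta$ for at least $S/2$ integers in $[S,2S]$. Now apply (i).
\end{proof}

\section{Hausdorff dimension 1/2}\label{s:half}

Both lower bounds follow from the next statement.

\begin{theorem}\label{thm:lower}
There is $\rho_0=\rho_0(g,\alpha)$ with the following property. Suppose $X$ has a $2\alpha$-separated splitting in which each $L_i$, $i\ge1$, contains a vector $z_i$ with $0<v\times z_i<1/\rho_0$. If $X$ is not square-tiled and \eqref{eq:PM} holds, then $\Hdim\NE(X)\ge\frac12$.
\end{theorem}

\subsection{Tree of splittings}
Fix $0<\eps\le\frac18$, and take $P$ large in terms of $\eps$. Let $C$ be given by Proposition~\ref{prop:dio}, and put $b=\max(3C,b_0)$.

A node of the tree is a balanced splitting $\sigma$ of a surface $G_\sigma X$, with $G_\sigma\in\SL_2(\R)$. We write $m(\sigma)$ for its number of children, and $M(\sigma)$ for the product of $m$ over its ancestors. A \emph{Diophantine node} is $(\rho,B_1)$-balanced. A \emph{Liouville node} is an unstable close splitting, together with its model $\sigma_*$. The root is Diophantine. Children are defined by three rules.

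\smallskip
\emph{Diophantine step.} At a Diophantine node put $S=\rho^{4b/\eps}$. By Lemma~\ref{lem:balance}(ii), we can choose at least $S\rho^{-3b}/8$ numbers $s\in[S/2,S]$, at mutual distance at least $\rho^{3b}$, for which $u_s\sigma$ has a $(\rho,B_2)$-balanced marking. Each $s$ gives one child. If $u_s\sigma$ satisfies (b), the child is the Liouville node given by Proposition~\ref{prop:lio}(i). Otherwise it is the Diophantine node of level $2\rho$ given by (a).

\smallskip
\emph{Liouville step.} At a Liouville node with $\eta\le\rho^{-P}$, take the children given by Proposition~\ref{prop:lio}(ii) with
\begin{equation}\label{eq:S}
S=\min\big\{\eta^{-1/4},\ \max(\rho^P,M(\sigma)^\eps)\big\}.
\end{equation}
We put $s=k\beta$.

\smallskip
\emph{Exit step.} At a Liouville node with $\eta>\rho^{-P}$, alternative (b) fails. The only child is the Diophantine node of level $2\rho$ given by (a). We put $s=0$.

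\smallskip
Since $X$ is not square-tiled, $\eta$ is never zero. Each Liouville step at least doubles it. So along any branch, each level consists of one Diophantine step, possibly followed by finitely many Liouville steps and one exit step.

Within one level the areas move by $O(\rho^{-c})$, because the areas of Liouville nodes stay within $O(\rho^{-P/3})$ of those of the model. The levels double. Hence all nodes are $\alpha$-separated if the root has a fixed extra margin and large enough level.

The required level depends on $\eps$, but this causes no difficulty. Choose $\rho_0$ large enough for $\eps=\frac18$. Lemma~\ref{lem:balance}(i) gives a root of level $\rho_0$. One branch of its tree contains $\frac32\alpha$-separated Diophantine nodes of arbitrarily large level. For any other $\eps$ we take one of these as the root. From now on constants may depend on $X$ and $\eps$.

At the $j$-th level we have $\rho\asymp2^j$ and $\log M\ge cj^2$. So every fixed power of $\rho$ is $O(M^\eps)$, and
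\begin{equation}\label{eq:m}
m(\sigma)=O\big(M(\sigma)^\eps\big).
\end{equation}

The matrix from the coordinates of a child to those of its parent is $u_{-s}h$. Here $h$ is $b_0$-transverse for a Liouville child and $b$-transverse for a Diophantine child. In a Liouville step its norm is at most $S\rho^{O(1)}\le m^{1+2\eps}$, because $S\ge\rho^{P/4}$. For the Diophantine step and the exit step of one level, the product of the two norms is $O(S\rho^{2b})\le m^{1+2\eps}$, where $m$ belongs to the Diophantine step. Therefore
\begin{equation}\label{eq:G}
\|G_\sigma\|=O\big(M(\sigma)^{1+2\eps}\big).
\end{equation}
In the same way, the marking of $\sigma$ differs from that of the root by an integer matrix of norm $M(\sigma)^{O(1)}$.

\subsection{The Cantor set arising from the tree}
In its own coordinates, give a Diophantine node the cone $\{|x|\ge\rho^{3b}|y|\}$, and give a Liouville node the cone $\{|x|\ge\rho^{3b_0}|y|\}$. Let $I(\sigma)$ be the corresponding arc of directions on $X$.

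\begin{lemma}\label{lem:cantor}
The arcs of the children of $\sigma$ lie in $I(\sigma)$, and their mutual distances are at least $cM(\sigma)^{-2-8\eps}$. Along each branch the arcs shrink to a single direction $\theta$, and the slits $v_j$ on $X$ satisfy $v_j\times\theta\to0$.
\end{lemma}
\begin{proof}
Let $h$ be $b'$-transverse, with second row $(r,r')$, and let $|x|\ge\rho^{3b'}|y|$. Then
\[
|rx+r'y|\ge\tfrac12|rx|\ge2|y| .
\]
The slopes of $h(x,y)$ and $h(1,0)$ differ by $|y|/|r(rx+r'y)|<1$. The slope of $h(1,0)$ has absolute value at most $\rho^{2b'}$.

So the cone of a child consists of slopes within $\rho^{2b'}+1$ of $s$. In Diophantine and Liouville steps, the size and spacing of the numbers $s$ show that these cones lie in the cone of the parent and that their slopes are at least $1$ apart. All these slopes are at most $m(\sigma)^2$. Hence the gaps on $X$ are at least $c\,m(\sigma)^{-4}\|G_\sigma\|^{-2}$, and we conclude by \eqref{eq:m} and \eqref{eq:G}. In an exit step the slopes are at least $\rho^P-1\ge\rho^{3b_0}$.

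Now let $\theta$ lie in all the arcs of a branch. By the displayed inequality, the second coordinate of $G_\sigma\theta$ at least halves at each step. So $v_j\times\theta\to0$. Since $|v_j|$ is bounded below, $\theta$ is unique.
\end{proof}

Let $F$ be the set of these limit directions. Give the branches through $\sigma$ total mass $1/M(\sigma)$. Suppose an arc $J$ contains two points of $F$, and let $\sigma$ be the last node with $J\cap F\subset I(\sigma)$. Then $J$ meets the arcs of two children. So $|J|\ge cM(\sigma)^{-2-8\eps}$, while the mass of $J$ is at most $1/M(\sigma)$. The mass distribution principle gives
\begin{equation}\label{eq:dim}
\Hdim F\ge\frac1{2+8\eps}.
\end{equation}

\subsection{Summability}
The P\'erez-Marco condition is used only here.

\begin{lemma}\label{lem:sum}
If \eqref{eq:PM} holds, then $F\subset\NE(X)$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:MS} and Lemma~\ref{lem:cantor}, it is enough to show that $\sum|T_1\triangle T_1'|$ converges along each branch. The Diophantine and exit steps at the $j$-th level contribute $O(2^{-cj})$.

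Suppose the $j$-th level contains Liouville nodes. Put $\lambda_j=\log(1/\eta)$ at the first of them. We claim that this level has $O(\log\lambda_j)$ Liouville steps.
\begin{itemize}
\item A step with $S=\eta^{-1/4}$ multiplies $\log(1/\eta)$ by at most $\frac78$.
\item By \eqref{eq:S}, any other step has $M^\eps\le S\le e^{\lambda_j}$, and it multiplies $\log M$ by at least $1+\eps/2$.
\end{itemize}
Each kind therefore occurs $O(\log\lambda_j)$ times. Put $\lambda_j=1$ at the other levels. Each Liouville step exchanges area $O(2^{-j})$, so we must prove
\begin{equation}\label{eq:goal}
\sum_j2^{-j}\log\lambda_j<\infty .
\end{equation}

Let $\mu_j$ be the value of $\log M$ just after the Diophantine step of the $j$-th level. Call $j$ \emph{long} if $\lambda_j>C_1\mu_j$, where $C_1$ is a large constant. For a long $j$, let $N=O(2^j)$ be the denominator of the model. Returning to the basis of $X$ gives
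\[
\langle N\Omega(X)\rangle\le e^{O(\mu_j)-\lambda_j}\le e^{-\lambda_j/2}.
\]
Choose $k$ with $q_k\le N<q_{k+1}$. Then $\langle q_k\Omega(X)\rangle\le\langle N\Omega(X)\rangle$. By \eqref{eq:best}, we get $\log\lambda_j\le\log\log q_{k+1}+O(1)$. Since $2^j\ge cq_k$, the sum of $2^{-j}$ over the long levels with a given $k$ is $O(1/q_k)$. So \eqref{eq:PM} yields
\begin{equation}\label{eq:long}
\sum_{j\text{ long}}2^{-j}\log\lambda_j<\infty .
\end{equation}

A Liouville step multiplies $M$ by at most $2S$, and it multiplies $\eta$ by at least $S^{1/2}$. Hence $\mu_{j+1}=O(\mu_j+\lambda_j)$. If $j$ is not long, then $\lambda_j=O(\mu_j)$. By induction,
\[
\log\lambda_j\le O(j+1)+\sum_{i\le j,\ i\text{ long}}\log\lambda_i .
\]
Together with \eqref{eq:long}, this proves \eqref{eq:goal}.
\end{proof}

Theorem~\ref{thm:lower} follows from \eqref{eq:dim} and Lemma~\ref{lem:sum} by letting $\eps\to0$.

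\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
The given splitting is $2\alpha$-separated for some $\alpha$. Each group $v\times L_i$ with $i\ge1$ is dense in $\R$. So $X$ is not square-tiled, and it has the vectors $z_i$ required in Theorem~\ref{thm:lower}. Combine that theorem with \eqref{eq:masur} and Theorem~\ref{thm:zero}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a small $\alpha$. Let $\mathcal O$ be the set of surfaces having a splitting as in Theorem~\ref{thm:lower}, with strict inequalities on the areas. This set is nonempty and $\SL_2(\R)$-invariant. By Lemma~\ref{lem:odd} it is open in $\Hodd$.

By Eskin, Mirzakhani and Mohammadi \cite[Theorem 2.2]{EMM}, every closed invariant subset of a stratum is a finite union of affine invariant submanifolds, and each of these is an orbit closure. We take $\cE$ to be the complement of $\mathcal O$.

Let $X\in\mathcal O$. If $X$ is square-tiled, then $\NUE(X)$ is countable \cite{Ve}. Otherwise the result follows from Theorem~\ref{thm:zero}, Theorem~\ref{thm:lower} and \eqref{eq:masur}.
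\end{proof}

\end{document}
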